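# Cremona groups of Severi–Brauer varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether the group of birational automorphisms of a Severi–Brauer variety of dimension at least 2 can be simple. A negative answer was known for projective spaces and for surfaces. We show that the answer is negative for every Severi–Brauer variety over a number field, a $p$-adic field, or $\mathbb C(x,y)$. Over an arbitrary subfield of $\mathbb C$, the only possible exceptions come from division algebras of 2-power degree. For the generic division algebra of degree a power of $p$, in characteristic 0, we prove much more: the group is residually nilpotent, and its finitely generated subgroups are residually finite $p$-groups.

## Introduction

An old question, going back to Enriques, asks whether the Cremona group $\operatorname{Bir}(\mathbb P^d_F)$ is simple. For $d=2$ it is not, by Cantat and Lamy [CL] and, over any field, by Lonjou [Lo]. For $d\ge 3$ and $F\subset\mathbb C$ it is not, by Blanc, Lamy and Zimmermann [BLZ]. Lin and Shinder [LS] found a second method, which works for many $d$ and $F$. The same question makes sense for any form of projective space, that is, for the Severi–Brauer variety $X$ of a central simple algebra $A$. Blanc, Schneider and Yasinsky [BSY] answered it for nonsplit surfaces over perfect fields, using the Sarkisov program. We know of no earlier result for nonsplit $X$ of larger dimension.

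Here we answer the question in all dimensions over number fields, $p$-adic fields and $\mathbb C(x,y)$: the group $\operatorname{Bir}(X)$ is never simple (5.2). Over a general subfield of $\mathbb C$ one case is left open. It is that of a division algebra of 2-power degree whose index drops at every discrete valuation with perfect residue field (5.1).

The essential case is that of a division algebra of prime power degree. Then $X$ is not ruled, and $\operatorname{Bir}(X)$ can be very different from the usual Cremona group. If $A$ remains a division algebra at a suitable valuation of $F$, the whole group fixes a valuation of $F(X)$, and so has congruence subgroups. If $A$ is generic, the whole group *is* a congruence subgroup. It is then residually nilpotent and has no nontrivial perfect subgroup (5.3). Cantat has asked whether finitely generated subgroups of Cremona groups are residually finite (see [Co]), and 5.3 gives a positive answer for these forms of $\mathbb P^d$.

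The paper is arranged as follows. The rest of this introduction fixes notation and states the results we quote. Section one splits the ramification of $A$ without losing any of its index, and constructs the congruence subgroups. Section two treats a symbol algebra at a prime where the ramification is wild. Sections three and four use no valuation on $F$; they adapt the methods of [LS] and [BLZ] to odd degree and to ruled $X$ respectively. Section five collects the main results.

Let $A$ be a central simple $F$-algebra of degree $n$. Its Severi–Brauer variety $X=X(A)$ parametrizes the left ideals of codimension $n$. If $A_{\bar F}=\operatorname{End}(V)$, then $X_{\bar F}=\mathbb P(V)$, the space of lines in $V$. We write $X_m(A)$ for the corresponding form of the Grassmannian $\operatorname{Gr}(m,V)$. The following facts are standard ([GS] Chapter 5, [KMRT] §1, [LN] Chapter 13).

- $X$ is determined by $n$ and the Brauer class $[A]$, and $\operatorname{Aut}(X)=A^*/F^*$.
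- A subvariety of $X$ which becomes linear over $\bar F$ is a Severi–Brauer variety with the same class.
- $X(M_r(D))$ is birational to the product of $X(D)$ and a projective space.
- $X_m(A)$ has a point over a field $E\supset F$ if and only if the index of $A_E$ divides $m$.

We identify $\operatorname{Bir}(X)$ with the group of $F$-automorphisms of $F(X)$. It embeds in $\operatorname{Bir}(X_E)$ for any field $E\supset F$.

The one deep fact about $X$ that we need is due to Karpenko ([Ka] Theorem 2.1).

**Theorem 0.1.** *Let $A$ be a division algebra of prime power degree over any field. Then every rational map $X(A)\dashrightarrow X(A)$ is dominant.*

Suppose $K/F$ is cyclic of degree $n$ with generator $\sigma$, and $b\in F^*$. The cyclic algebra $(K/F,\sigma,b)$ is $\bigoplus_{i<n}Ky^i$, where $yz=\sigma(z)y$ for $z\in K$ and $y^n=b$. Its Severi–Brauer variety has the following classical description.

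**Lemma 0.2.** *If $A=(K/F,\sigma,b)$, then the affine variety $N_{K/F}(c)=b$ is isomorphic to a dense open subset of $X(A)$.*

*Proof.* The left ideals complementary to $K$ form an open subset of $X(A)$. If $I$ is one of them, then $A/I$ is identified with $K$, and $y$ acts by $z\mapsto\sigma(z)c$ for a unique $c$. The relation $y^n=b$ says that $N(c)=b$. Conversely, any such $c$ makes $K$ an $A$-module, and $I$ is the annihilator of $1$. The same holds after tensoring with any commutative $F$-algebra. ∎

Next let $L/F$ be a field extension and $w:L^*\to\mathbb R$ a valuation. For $r>0$ define the **congruence subgroup**
$$G_r=\{f\in\operatorname{Aut}_F(L)\ :\ w(f(z)-z)\ge w(z)+r\text{ for all }z\in L^*\}.$$
The condition says that $f(z)/z$ lies in the multiplicative group $U_r=\{u: w(u-1)\ge r\}$. It is therefore enough to check it on generators of $L^*$.

**Lemma 0.3.** *The $G_r$ are normal subgroups of the stabilizer of $w$. They satisfy $\bigcap_rG_r=1$ and $[G_r,G_s]\subset G_{r+s}$. If $p$ is a prime, $0<\epsilon\le\min(r,w(p))$ and $f\in G_r$, then $f^p\in G_{r+\epsilon}$.*

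*Proof.* An automorphism $f$ lies in $G_r$ exactly when the additive map $\delta_f=f-1$ raises values by at least $r$. Such an $f$ preserves $w$. The identities $fg-1=\delta_fg+\delta_g$ and $f^{-1}-1=-\delta_ff^{-1}$ show that $G_r$ is a group. Normality and $\bigcap G_r=1$ are clear. The remaining claims follow from
$$fgf^{-1}g^{-1}-1=(\delta_f\delta_g-\delta_g\delta_f)f^{-1}g^{-1},\qquad f^p-1=p\,\delta_f+\sum_{i\ge2}\binom pi\delta_f^{\,i}.\qquad ∎$$

We also use the invariant of [LS]. Let $\phi:X\dashrightarrow X'$ be a birational map of smooth projective $F$-varieties, and use $\phi$ to identify their function fields. The prime divisors of $X$ and of $X'$ give two sets $S,S'$ of discrete valuations, with finite symmetric difference. Set
$$c(\phi)=\sum_{D\in S'\setminus S}[D]-\sum_{D\in S\setminus S'}[D],$$
an element of the free abelian group on the birational classes of integral $F$-varieties. The next statement is immediate from this description.

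**Lemma 0.4** ([LS]). *We have $c(\psi\circ\phi)=c(\psi)+c(\phi)$. In particular, each coefficient of $c$ is a homomorphism $\operatorname{Bir}(X)\to\mathbb Z$.*

Finally, the **covering gonality** of a complex variety is the least gonality of the curves in a covering family. The following is obtained from Theorem D of [BLZ], and the computation of that homomorphism on $\mathbb P^1$-bundles in Section 6 there, by sending every generator of the target to $1\in\mathbb Z/2\mathbb Z$.

**Theorem 0.5.** *For $d\ge3$ there are an integer $g$ and a homomorphism $\Phi:\operatorname{Bir}(\mathbb P^{d-1}_{\mathbb C}\times\mathbb P^1_{\mathbb C})\to\mathbb Z/2\mathbb Z$ with the following property. Let $u\in\mathbb C(\mathbb P^{d-1})^*$. Then the value of $\Phi$ on $(z,t)\mapsto(z,u(z)t)$ is the number, modulo 2, of irreducible hypersurfaces of covering gonality greater than $g$ along which $u$ has odd order.*

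To produce such hypersurfaces we use a special case of [BDELU] Theorem 1.10.

**Theorem 0.6.** *Let $T$ be a smooth projective complex variety of positive dimension and $H$ a very ample divisor on $T$. If $r\ge0$ and $K_T-rH$ is base point free, then $T$ has covering gonality at least $r+2$.*

## Section One: Splitting the ramification

In this section the characteristic is arbitrary and $n>1$ is a prime power. We begin with algebras that have good reduction.

Birational automorphisms are known to specialize when the closed fiber is not ruled ([MM]; see [CJS] for a use of the resulting homomorphism). Our closed fiber is geometrically a projective space, and we argue instead from 0.1.

**Proposition 1.1.** *Let $R$ be a discrete valuation ring with field of fractions $E$, prime element $s$ and residue field $\kappa$. Let $\mathcal A$ be an Azumaya $R$-algebra of degree $n$ such that $\bar{\mathcal A}=\mathcal A/s\mathcal A$ is a division algebra. Set $X=X(\mathcal A_E)$. Then there is a discrete valuation $w$ of $E(X)$, with $w(s)=1$, such that:*

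*a) every element of $\operatorname{Bir}(X)$ preserves $w$;*

*b) for $j\ge1$, every element of $1+s^j\mathcal A$ defines an automorphism of $X$ lying in $G_j$.*

*Proof.* Let $\mathcal X$ be the Severi–Brauer scheme of $\mathcal A$. It is smooth and projective over $R$, with closed fiber $\bar X=X(\bar{\mathcal A})$. Let $\mathcal O$ be its local ring at the generic point $\eta$ of $\bar X$. This is a discrete valuation ring with prime element $s$ and residue field $\kappa(\bar X)$, and we take $w$ to be its valuation.

Let $f$ be an $E$-automorphism of $E(X)$. The valuation ring $f(\mathcal O)$ dominates $R$, and its residue field is $\kappa$-isomorphic to $\kappa(\bar X)$. Since $\mathcal X$ is proper, $f(\mathcal O)$ dominates the local ring of some point $\xi\in\bar X$. We get a $\kappa$-embedding $\kappa(\xi)\subset\kappa(\bar X)$, that is, a rational map $\bar X\dashrightarrow\bar X$ sending $\eta$ to $\xi$. By 0.1, $\xi=\eta$. Thus $f(\mathcal O)$ dominates the valuation ring $\mathcal O$, and so equals it. This proves a).

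An element of $1+s^j\mathcal A$ defines an automorphism $f$ of $\mathcal X$ which is the identity modulo $s^j$. Hence $f(u)/u\in U_j$ for all $u\in\mathcal O^*$. Since $f(s)=s$, and $\mathcal O^*$ and $s$ generate $E(X)^*$, we have $f\in G_j$. ∎

As it stands 1.1 never applies to a number field, because there are no noncommutative division algebras over a finite field. The places where a division algebra survives are those where it ramifies. So we must split the ramification while keeping the index.

The technique is that of [S] 0.6. One adjoins a root of a prime element, and follows the residual Brauer class as the prime element is multiplied by a unit. In [S] the unit is chosen to kill the residual class. We take it to be an indeterminate, which makes the residual class as large as possible.

**Lemma 1.2.** *Let $F$ have a discrete valuation with perfect residue field. Let $A$ be a central simple $F$-algebra of degree $n$ which is a division algebra over the completion $\hat F$. Then there is a discrete valuation ring $R$ dominating that of $F$, with field of fractions $E$, such that $A_E\cong\mathcal A_E$ for some $\mathcal A$ as in 1.1.*

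*Proof.* Let $\pi$ be a prime element of $F$ and $\kappa_0$ the residue field. By Witt's theorem ([Se] Chapter XII),
$$[A_{\hat F}]=\beta+(\chi,\pi),$$
where $\beta$ is the unramified lift of a class $\bar\beta\in\operatorname{Br}(\kappa_0)$ and $\chi\in H^1(\kappa_0,\mathbb Q/\mathbb Z)$. Over any complete discretely valued field, a class of this form has index
$$\operatorname{ord}(\chi)\cdot\operatorname{ind}\big(\bar\beta_{\kappa_0(\chi)}\big)\tag{$*$}$$
by [JW] Theorem 5.15. So the number $(*)$ is $n$, and in particular $n\chi=0$.

Give $F(t)$ the Gauss valuation, adjoin $s$ with $s^n=t\pi$, and let $E$ be the completion. Its valuation ring $R$ has prime element $s$ and residue field $\kappa_0(t)$. Since $n\chi=0$, we have $[A_E]=\beta+(\chi,t^{-1})$. This class lies in $\operatorname{Br}(R)$, and its residual class is
$$\gamma=\bar\beta+(-\chi,t)\in\operatorname{Br}(\kappa_0(t)).$$
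By $(*)$ again, $\gamma$ has index $n$ over $\kappa_0((t))$, and so index at least $n$ over $\kappa_0(t)$.

As $R$ is complete, the division algebra in the class $\gamma$ lifts to an Azumaya $R$-algebra $\mathcal A$. Then $\mathcal A_E$ is a division algebra of degree at least $n$ in the class of $A_E$. Hence $\mathcal A_E\cong A_E$. ∎

**Theorem 1.3.** *Let $F$ and $A$ be as in 1.2, with $n>1$ a prime power. Then $\operatorname{Bir}(X(A))$ has a descending sequence of nontrivial normal subgroups with trivial intersection. In particular, it is not simple.*

*Proof.* Take $E$ and $\mathcal A$ from 1.2 and $w$ from 1.1, and set $N_j=G_j\cap\operatorname{Bir}(X(A))$. By 1.1 a) and 0.3, the $N_j$ are normal and have trivial intersection. Choose $a\in A$ not in $F$. For $m$ large, $1+\pi^ma$ lies in $1+s^j\mathcal A$. It is not central, so by 1.1 b) it defines a nontrivial element of $N_j$. ∎

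## Section Two: Wild ramification

Let $p$ be a prime and $n>1$ a power of $p$. Let $k$ be a field of characteristic 0 containing a primitive $n$-th root of one, $\zeta$. In this section $F=k(a,b)$, with $a,b$ independent variables. Set $K=F(x)$, where $x^n=a$, and let $\sigma(x)=\zeta x$. We study the symbol algebra $A=(K/F,\sigma,b)$ and its variety $X$.

Write $c=\sum_{i<n}c_ix^i$. By 0.2, $F(X)$ is generated over $F$ by the $c_i$, subject to the single relation $N(c)=b$. Eliminating $b$, we see that
$$L=F(X)=k(a,c_0,\dots,c_{n-1})\quad\text{and}\quad M=K\otimes_FL=k(x,c_0,\dots,c_{n-1})$$
are rational function fields over $k$ in the displayed variables. The extension $M/L$ is cyclic with generator $\sigma$.

Extend the $p$-adic valuation of $\mathbb Q$ to a valuation $v:k^*\to\mathbb R$. One can do this by taking the Gauss valuation on a transcendence basis, and then any extension to $k$. Set $\epsilon=v(\zeta-1)$. Because $n$ is a power of $p$,
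$$0<\epsilon\le v(p).$$
Let $w$ be the Gauss valuation on $M$. Thus the value of a polynomial in $x$ and the $c_i$ is the least value of one of its coefficients.

**Lemma 2.1.** *a) For all $z\in M^*$ we have $\sigma(z)/z\in U_\epsilon$.*

*b) For all $l_i\in L$ we have $w(\sum_{i<n}l_ix^i)=\min_iw(l_i)$.*

*Proof.* In a) we may assume $z$ is a polynomial. Then $\sigma(z)-z$ is obtained from $z$ by multiplying each coefficient by some $\zeta^i-1$, and $v(\zeta^i-1)\ge\epsilon$. In b) we may clear denominators and assume the $l_i$ are polynomials in $a=x^n$ and the $c_j$. Then no monomial occurs in two of the $l_ix^i$. ∎

The idea of the next proof is as follows. Modulo the maximal ideal, $N(c)=b$ becomes $\sum c_i^na^i=b$. In characteristic $p$, this equation has at most one solution over any field in which $a$ is not a $p$-th power. So the reduction of $X$ has no rational self-map other than the identity. Totaro [To] observed this kind of rigidity for quasilinear quadrics in characteristic 2. Hilbert's Theorem 90 turns it into a uniform estimate in characteristic 0.

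**Theorem 2.2.** *With respect to the restriction of $w$ to $L$, we have $\operatorname{Bir}(X)=G_\epsilon$.*

*Proof.* Let $f$ be an $F$-automorphism of $L$. Set $c_i'=f(c_i)$ and $c'=\sum c_i'x^i$. Since $f$ fixes $F$, we have $N(c')=b=N(c)$. By Hilbert's Theorem 90 for $M/L$, there is a $z\in M^*$ with $c'=c\,\sigma(z)/z$. As $w(c)=0$, 2.1 a) gives $w(c'-c)\ge\epsilon$. By 2.1 b),
$$w(c_i'-c_i)\ge\epsilon\quad\text{for all }i.$$

Now let $P\in k[a,c_0,\dots,c_{n-1}]$ satisfy $w(P)=0$. Its coefficients lie in the valuation ring of $w$, as do $a$, the $c_i$ and the $c_i'$. Hence $f(P)-P$ lies in the ideal of that ring generated by the $c_i'-c_i$. That is, $f(P)/P\in U_\epsilon$. The group $L^*$ is generated by such $P$ together with $k^*$, which $f$ fixes. Therefore $f\in G_\epsilon$. ∎

**Corollary 2.3.** *$\operatorname{Bir}(X)$ has a descending sequence of normal subgroups $N_m$, $m\ge1$, with trivial intersection, such that $\operatorname{Bir}(X)/N_m$ is nilpotent of class less than $m$ and has exponent dividing $p^{m-1}$.*

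*Proof.* Set $N_m=G_{m\epsilon}$. By 2.2, $N_1$ is the whole group. By 0.3, $N_{m+1}$ contains $[N_1,N_m]$ and the $p$-th power of every element of $N_m$. ∎

*Remark.* The group is not small. It contains $A^*/F^*$, which is Zariski dense in a form of $\operatorname{PGL}_n$, and so by the Tits alternative it contains nonabelian free groups.

## Section Three: Odd degree

In this section $F$ is any field of characteristic 0, $A$ has odd degree $n\ge5$, and $X=X(A)$. We will find an element of $\operatorname{Bir}(X)$ on which the invariant of 0.4 is nonzero.

Lin and Shinder did this for projective spaces, using pairs of genus one curves $C$, $\operatorname{Pic}^2C$ and pairs of Calabi–Yau varieties. We need a map which exists for every $A$. Tregub [Tr] showed that $X(A)$ is birational to the variety of the same dimension with class $2[A]$. We use a map of this kind built from alternating forms. Its centers form the Pfaffian–Grassmannian pair, studied for $n=7$ in [BC].

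We work first over $\bar F$. Let $V$ have dimension $n$, and let $W\subset\Lambda^2V^*$ be a general subspace of dimension $n$. Define
$$\Gamma=\{(v,\omega)\in\mathbb P(V)\times\mathbb P(W):\ \omega(v,\cdot)=0\},$$
$$Y=\{\Lambda\in\operatorname{Gr}(2,V):\ \omega|_\Lambda=0\text{ for all }\omega\in W\}.$$
Let $Z\subset\mathbb P(W)$ be the scheme of forms with kernel of dimension at least 3, defined by the submaximal Pfaffians.

**Lemma 3.1.** *a) $Y$ is smooth and irreducible of dimension $n-4$, with trivial canonical bundle.*

*b) $Z$ is normal and irreducible of dimension $n-4$, with trivial dualizing sheaf, and $h^0(\mathcal O_Z(1))=n$.*

*c) $\Gamma$ is smooth and irreducible, and both of its projections are birational. The projection to $\mathbb P(W)$ has a single exceptional divisor $E_Z$, generically a $\mathbb P^2$-bundle over $Z$. The projection to $\mathbb P(V)$ has a single exceptional divisor $E_Y$, birational to $Y\times\mathbb P^2$.*

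*Proof.* The variety $Y$ is the section of $\operatorname{Gr}(2,V)$ by $n$ general hyperplanes. So a) follows from Bertini's theorem and adjunction.

For $r$ odd, the forms with kernel of dimension $r$ make up a smooth locus of codimension $r(r-1)/2$ in $\Lambda^2V^*$. By Bertini's theorem the corresponding locus in $\mathbb P(W)$ is smooth of that codimension, or empty. Thus $Z$ has codimension 3, and [BE] gives a resolution
$$0\to\mathcal O(-n)\to\mathcal O(-\tfrac{n+1}2)^n\to\mathcal O(-\tfrac{n-1}2)^n\to\mathcal O\to\mathcal O_Z\to0.$$
It shows that $Z$ is Cohen–Macaulay and connected, with trivial dualizing sheaf and $h^0(\mathcal O_Z(1))=n$. Near a form with $r=3$, the Pfaffians generate the same ideal as the three entries of a $3\times3$ alternating Schur complement, and $Z$ is smooth there. The rest of $Z$ has codimension at least 7. So $Z$ is normal, and b) follows.

The pairs $(v,\omega)\in\mathbb P(V)\times\mathbb P(\Lambda^2V^*)$ with $\omega(v,\cdot)=0$ form a projective bundle over $\mathbb P(V)$. The preimage of $\mathbb P(W)$ in this bundle is $\Gamma$, which is therefore smooth of dimension $n-1$. The fiber of $\Gamma$ over $\omega$ is $\mathbb P(\ker\omega)$, which is nonempty and connected. Hence $\Gamma$ is irreducible and birational to $\mathbb P(W)$. The preimage of the locus with kernel of dimension $r$ has codimension $(r-1)(r-2)/2$. This equals 1 only for $r=3$, which gives the statement about $E_Z$.

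The fiber of $\Gamma$ over $v$ is the projectivized kernel of
$$W\to(V/v)^*,\qquad\omega\mapsto\omega(v,\cdot).$$
It is a $\mathbb P^e$, where $e$ is the dimension of the cokernel. Here $W$ is a general $n$-dimensional space of sections of the globally generated bundle $\Omega^1(2)$, of rank $n-1$. So the locus $D_e$ of those $v$ with given $e$ is empty or of codimension $e(e+1)$, and its preimage in $\Gamma$ has codimension $e^2$. Thus $\Gamma\to\mathbb P(V)$ is birational, and its exceptional divisors are generically $\mathbb P^1$-bundles over the components of $D_1$.

Finally, the pairs $(v,\Lambda)$ with $v\subset\Lambda\in Y$ form a $\mathbb P^1$-bundle over $Y$, irreducible of dimension $n-3$. It maps onto $\bigcup_{e\ge1}D_e$, with fibers $\mathbb P^{e-1}$ over $D_e$. For $e\ge2$ the part over $D_e$ has dimension at most $n-2-e^2<n-3$. So $D_1$ is irreducible and birational to $Y\times\mathbb P^1$, which proves c). ∎

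**Lemma 3.2.** *Suppose $n\ge7$. Let $Y$ and $Z$ be as in 3.1, possibly for two different choices of $W$. Then $Y\times\mathbb P^2$ is not birational to $Z\times\mathbb P^2$ over $\bar F$.*

*Proof.* Suppose it is. Since $Y$ is not uniruled, the resulting map $Z\times\mathbb P^2\dashrightarrow Y$ factors through a dominant map $\psi:Z\dashrightarrow Y$. The dimensions of $Y$ and $Z$ agree, and $\bar F(Y)$ is algebraically closed in $\bar F(Y\times\mathbb P^2)$. So $\psi$ is birational.

Let $Z^\circ$ be the open set where $Z$ is smooth and $\psi$ is defined. Its complement has codimension at least 2, so every regular function on $Z^\circ$ is constant. Pull back a nowhere vanishing top form on $Y$. The result is a nonzero section of the trivial canonical bundle of $Z^\circ$, and so vanishes nowhere. Hence $\psi$ is étale on $Z^\circ$ and, being birational, is an open immersion there.

As $\dim Y\ge3$, the Lefschetz theorem gives $\operatorname{Pic}(Y)=\mathbb Z\,\mathcal O_Y(1)$. So the complement of any prime divisor of $Y$ is affine. Since $Z^\circ$ has only constant functions, $Y\setminus Z^\circ$ contains no divisor. It follows that $\mathcal O_Z(1)$ corresponds to some $\mathcal O_Y(m)$ with the same sections, and clearly $m\ge1$. But then
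$$n=h^0(\mathcal O_Y(m))\ge h^0(\mathcal O_Y(1))\ge\binom n2-n>n,$$
a contradiction. ∎

We now descend to $F$, with $A_{\bar F}=\operatorname{End}(V)$. The algebra $\operatorname{End}(\Lambda^2V^*)$ descends to a central simple $F$-algebra $B$ of class $-2[A]$, and the subspaces $W$ are parametrized by $X_n(B)$. The index of $B$ divides $n$, so this variety has an $F$-point. The orbit of that point under $B^*$ is Zariski dense. We can therefore choose $W$ to be general and $F$-rational.

For such a $W$, the space $\mathbb P(W)$ descends to a Severi–Brauer variety $X_W$ of dimension $n-1$ and class $-2[A]$. All the constructions above are $\operatorname{PGL}(V)$-equivariant, so $\Gamma$, $Z$, $E_Y$ and $E_Z$ descend as well. We obtain a birational map over $F$,
$$\phi_W:X\dashrightarrow X_W,\qquad c(\phi_W)=[E_Y]-[E_Z].$$

**Theorem 3.3.** *Suppose that $n\ge7$ is odd, or that $n=5$ and $A$ is a division algebra. Then $\operatorname{Bir}(X)$ has $\mathbb Z$ as a quotient. In particular, it is neither simple nor generated by elements of finite order.*

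*Proof.* First let $n\ge7$. Choose $m\ge1$ with $(-2)^m\equiv1$ modulo $n$. Repeating the construction gives maps
$$X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_m,$$
where $X_i$ has class $(-2)^i[A]$. Then $X_m\cong X$, so the composite gives an element $f\in\operatorname{Bir}(X)$. Computed over $\bar F$,
$$c(f)=\sum_{i<m}\big([Y_i\times\mathbb P^2]-[Z_i\times\mathbb P^2]\big).$$
By 3.2 the coefficient of $[Y_0\times\mathbb P^2]$ is positive. By 0.4 this coefficient is a nonzero homomorphism $\operatorname{Bir}(X)\to\mathbb Z$.

Now let $n=5$. Here we compute $c$ over $F$. By 3.1 b), $Z_{\bar F}$ is an elliptic normal quintic. Every elliptic normal quintic is defined by Pfaffians [BE], so the $j$-invariant of $Z$ is a nonconstant function of $W$. Choose general $F$-rational $W$ and $W'$ such that $j(Z)$ is different from $0$, $1728$ and $j(Z')$.

The curve $Z$ has no $F$-point, because it lies in the nonsplit variety $X_W$. Its hyperplane class has degree 5 and is Galois invariant. So $[Z]$ has order 5 in $H^1(F,J)$, where $J$ is the Jacobian. The curve $\operatorname{Pic}^2Z$ has class $2[Z]\neq\pm[Z]$. Since $\operatorname{Aut}(J)=\{\pm1\}$, it is not $F$-isomorphic to $Z$.

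Two points of $Z$ are forms whose kernels have dimension 3 in $V$, and so meet. Hence $\phi_W^{-1}$, which sends a form to its kernel, contracts every secant line of $Z$. Any four points of an elliptic normal quintic are linearly independent. So the secant variety of $Z$ is a divisor in $X_W$, birational to the family of secant lines over $\operatorname{Sym}^2Z$. By 3.1 c) its strict transform is $E_Y$.

Thus $E_Y$ has a rational map to $\operatorname{Pic}^2Z$, and $E_Z$ has one to $Z$, in both cases with geometrically rational generic fiber. A threefold with such a map to a genus one curve determines the curve, as the Albanese torsor of a smooth projective model. It follows that $E_Z$ is not $F$-birational to $E_Y$, $E_{Y'}$ or $E_{Z'}$. Choose an isomorphism $\iota:X_W\to X_{W'}$. Then $[E_Z]$ has coefficient $-1$ in $c(\phi_{W'}^{-1}\circ\iota\circ\phi_W)$, and we conclude by 0.4. ∎

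## Section Four: The ruled case

It remains to treat the algebras which are not division algebras of prime power degree. For these $X$ is ruled, and 0.5 applies with little extra work. The ruledness is due to Kollár [Ko] when the index is not a prime power, and we include the short argument.

**Lemma 4.1.** *Suppose $A$ has degree $n>1$ and is not a division algebra of prime power degree. Then $X(A)$ is birational to $T\times\mathbb P^1$, where $T$ is smooth, projective and geometrically rational.*

*Proof.* If $A=M_r(D)$ with $r>1$, this was recalled in the introduction. Otherwise $A=A_1\otimes A_2$, where the degrees $n_1,n_2$ are coprime and $1<n_1<n_2$. Then $X(A)_{\bar F}=\mathbb P(V_1\otimes V_2)$. A general tensor determines a subspace $S\subset V_2$ of dimension $n_1$. This defines a rational map $X(A)\dashrightarrow X_{n_1}(A_2)$, whose fibers have the linear spaces $\mathbb P(V_1\otimes S)$ as closures.

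Over the function field of $X_{n_1}(A_2)$, the index of $A_2$ divides both $n_1$ and $n_2$, so $A_2$ splits. The closure of the generic fiber is therefore the Severi–Brauer variety of $M_{n_1}(A_1)$ over that field. Hence $X(A)$ is birational to
$$X_{n_1}(A_2)\times X(A_1)\times\mathbb P^{n_1^2-n_1}.\qquad ∎$$

**Proposition 4.2.** *Suppose $F\subset\mathbb C$, and $A$ is as in 4.1 with $n\ge4$. Then $\operatorname{Bir}(X(A))$ has a subgroup of index 2.*

*Proof.* Set $d=n-1\ge3$ and take $T$ from 4.1. Fix a birational map $T_{\mathbb C}\dashrightarrow\mathbb P^{d-1}$. It embeds $\operatorname{Bir}(X(A))$ in $\operatorname{Bir}(\mathbb P^{d-1}_{\mathbb C}\times\mathbb P^1_{\mathbb C})$. We show that the homomorphism $\Phi$ of 0.5 is nonzero on this subgroup.

Let $H$ be very ample on $T$, with a nonzero section $h_0$. Let $m$ be a large even integer, $h$ a general section of $mH$ defined over $F$, and $D$ its zero divisor. Then $D$ is smooth and geometrically irreducible, with $K_D=(K_T+mH)|_D$. By 0.6 its covering gonality exceeds $g$ once $m$ is large.

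Our birational map contracts only finitely many divisors, and we may assume $D$ is not one of them. Only finitely many hypersurfaces of $\mathbb P^{d-1}$ are exceptional over $T_{\mathbb C}$, and we may assume $D$ contains none of their centers. Then $u=h/h_0^m\in F(T)$ has odd order along the strict transform of $D$, and even order along every other hypersurface of $\mathbb P^{d-1}$. The map $(z,t)\mapsto(z,u(z)t)$ of $T\times\mathbb P^1$ is defined over $F$, and by 0.5 its image under $\Phi$ is nonzero. ∎

## Section Five: The main theorems

**Theorem 5.1.** *Let $F$ be a field which embeds in $\mathbb C$. Let $A$ be a central simple $F$-algebra of degree $n\ge3$, and set $X=X(A)$.*

*a) If $A$ is not a division algebra of 2-power degree, then $\operatorname{Bir}(X)$ is not simple.*

*b) Suppose $A$ is a division algebra of 2-power degree, and remains one over the completion of $F$ at some discrete valuation with perfect residue field. Then $\operatorname{Bir}(X)$ is not simple.*

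*Proof.* For $n=3$, part a) is [Lo] if $A$ is split and [BSY] if it is not. Let $n\ge4$. If $A$ is not a division algebra of prime power degree, then by 4.2 the infinite group $\operatorname{Bir}(X)$ has a subgroup of index 2. If $A$ is a division algebra of odd prime power degree, we apply 3.3. Part b) is a case of 1.3. ∎

Over the following fields the hypothesis on the valuation in b) always holds, so the answer is complete.

**Corollary 5.2.** *Let $F$ be a number field, a finite extension of $\mathbb Q_p$, or the field $\mathbb C(x,y)$. Then no Severi–Brauer variety over $F$ of dimension at least 2 has a simple group of birational automorphisms.*

*Proof.* These fields embed in $\mathbb C$. Let $A$ be a division algebra of degree $n=2^m\ge4$. By 5.1 it suffices to find a valuation as in b).

Over a $p$-adic field we use the given valuation. Over a number field the index is the least common multiple of the local indices. So some place has local index $n$, and that place is finite because $n>2$.

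Over $\mathbb C(x,y)$, the class $[A]$ has order $n$ by de Jong's theorem [dJ]. Since $\operatorname{Br}(\mathbb P^2_{\mathbb C})=0$, a Brauer class is determined by its ramification along the curves of $\mathbb P^2$. Hence the ramification of $A$ has order $n$ along some curve, and $A$ has index $n$ over the completion there. The residue field has characteristic 0, so it is perfect. ∎

Finally, let $UD(k,n)$ be the generic division algebra of degree $n$ over $k$. It is the central localization of the $k$-algebra generated by $r\ge2$ generic $n\times n$ matrices.

**Theorem 5.3.** *Let $k$ be any field of characteristic 0, and let $n>1$ be a power of the prime $p$. Let $X$ be the Severi–Brauer variety of $UD(k,n)$ over its center. Then $\operatorname{Bir}(X)$ is residually nilpotent. It has no nontrivial perfect subgroup, its elements of finite order have $p$-power order, and each of its finitely generated subgroups is residually a finite $p$-group. The same is true for the symbol algebra of section two.*

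*Proof.* Set $k'=k(\zeta)(t_{lij})$, where the $t_{lij}$, for $1\le l\le r$ and $0\le i,j<n$, are independent variables. Let $A$ be the symbol algebra of section two over $F'=k'(a,b)$, and consider
$$T_l=\sum_{i,j}t_{lij}\,x^iy^j\in A.$$
Split the symbol algebra over an algebraic closure of $k(a,b)$. The $x^iy^j$ become a basis of the matrix algebra, so the entries of the $T_l$ are algebraically independent over $k$. Thus the $T_l$ generate a ring of generic matrices, and its central elements are scalars and lie in $F'$.

This embeds the center $F$ of $UD(k,n)$ in $F'$. By a dimension count, $UD(k,n)\otimes_FF'\cong A$. Hence $\operatorname{Bir}(X)$ is a subgroup of $\operatorname{Bir}(X(A))$.

By 2.3, every nontrivial element of $\operatorname{Bir}(X(A))$ survives in a nilpotent quotient of $p$-power exponent. A perfect subgroup, or an element of finite order prime to $p$, has trivial image in every such quotient. A finitely generated subgroup of such a quotient is a finite $p$-group. All the claims follow. ∎
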